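\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,latexsym}
\usepackage[margin=1.05in]{geometry}
\newcommand{\qed}{\hfill $\Box$\medskip}
\newcommand{\pf}{\noindent {\bf Proof.} }
\newcommand{\E}{{\mathbb{E}}}
\renewcommand{\P}{{\mathbb{P}}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\begin{document}

\title{Rainbow tight Hamilton cycles in $k$-partite $k$-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k>d\ge 1$ be integers, let $\ell=k-d$ and $j=\lceil \ell/2\rceil$, and put
\[
\beta_\ell={\ell\choose j}\frac{j^j(\ell+1-j)^{\ell-j}}{(\ell+1)^\ell}.
\]
We prove that for every $\eps>0$ and all large $n$, if $F_1,\ldots,F_{kn}$ are $k$-partite $k$-graphs on the same classes of size $n$, each with minimum $d$-degree at least $(1-\beta_\ell+\eps)n^\ell$, then $\{F_1,\ldots,F_{kn}\}$ admits a rainbow tight Hamilton cycle. The constant $1-\beta_\ell$ is best possible for all $k$ and $d$. For $k=3$ and $d=1$ it equals $5/9$, the leading constant in the theorem of Lu and Wang on rainbow perfect matchings. The same proof determines the rainbow threshold for non-partite $k$-graphs, which was known for $d\ge k-2$. We also show that, in contrast with graphs, the order of the colours along the cycle cannot be prescribed.
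\end{abstract}

\section{Introduction}

For a positive integer $k$, write $[k]=\{1,\ldots,k\}$. A \emph{$k$-graph} $F$ is a hypergraph whose edges all have size $k$. The \emph{degree} of a vertex set is the number of edges that contain it, and $\delta_d(F)$ is the smallest degree of a set of $d$ vertices. A $k$-graph is \emph{$k$-partite} with \emph{classes} $V_1,\ldots,V_k$ if these sets partition its vertex set and each edge has one vertex in each of them. For a $k$-partite $k$-graph, the minimum defining $\delta_d(F)$ runs only over the $d$-sets with at most one vertex in each class.

A \emph{window} of a linear or cyclic sequence of vertices consists of $k$ consecutive terms. A \emph{tight cycle} is a cyclic sequence of distinct vertices whose windows are all edges; it is \emph{Hamilton} if it contains every vertex. Let $F_1,\ldots,F_N$ be $k$-graphs, not necessarily distinct, on a common vertex set. We call their indices \emph{colours}. A matching or a tight cycle is \emph{rainbow} if its edges receive distinct colours in such a way that an edge of colour $c$ belongs to $F_c$.

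Lo and Markstr\"om \cite{LM} found the vertex degree threshold for perfect matchings in large $3$-partite $3$-graphs. Lu and Wang showed that it is also the rainbow threshold.

\begin{theorem}[Lu and Wang \cite{LW}]\label{LW}
There is an explicit function $\delta(n)=(5/9+o(1))n^2$, best possible for large $n$, with the following property. For large $n$, any $n$ $3$-partite $3$-graphs on the same classes of size $n$, each with minimum vertex degree greater than $\delta(n)$, admit a rainbow perfect matching.
\end{theorem}

The theory of perfect matchings has advanced quickly since then, in part through the proof of Feige's conjecture \cite{FHW}; for the partite problem with $k\ge4$ see \cite{LWY,HLWY}. The other central Dirac-type problem asks for a tight Hamilton cycle, which in a $k$-partite $k$-graph is a union of $k$ interlocking perfect matchings. Let $\beta_\ell$ be as in the abstract, so that
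\[
1-\beta_1=\tfrac12,\quad 1-\beta_2=\tfrac59,\quad 1-\beta_3=\tfrac58,\quad 1-\beta_4=\tfrac{409}{625},\qquad \beta_\ell\sim\sqrt{2/(\pi\ell)}.
\]
For a single non-partite $k$-graph, Han and Zhao \cite{HZ} proved that the relative $d$-degree threshold is at least $1-\beta_{k-d}$, and Lang and Sanhueza-Matamala \cite{LS22,LS24} conjectured equality. This was confirmed for $k-d=1$ by R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, for $k-d=2$ in \cite{RRRSS,PRRS,LS22}, and for $k-d=3$ by Lang, Schacht and Volec \cite{LSV}. The closest recent work is that of Lin, Wang, Zhang and Zhou \cite{LWZZ}, who approach the conjecture through large tight components.

Less is known about families. Joos and Kim \cite{JK} proved the rainbow form of Dirac's theorem, and Bradshaw \cite{Br} proved its bipartite analogue. Cheng, Han, Wang, Wang and Yang \cite{CHWWY} settled the non-partite case $d=k-1$. Gupta, Hamann, M\"uyesser, Parczyk and Sgueglia \cite{GHMPS} gave a general method and pointed out that it misses tight cycles under vertex degree conditions. Their question for $3$-graphs was answered by the next theorem.

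\begin{theorem}[Tang, Wang, Wang and Yan \cite{TWWY}]
Let $k\ge3$, $\eps>0$ and let $n$ be large. Any $n$ $k$-graphs on the same $n$ vertices, each with minimum $(k-2)$-degree at least $(5/9+\eps){n\choose2}$, admit a rainbow tight Hamilton cycle.
\end{theorem}

We know of no rainbow result with the optimal constant for $d\le k-3$. In the partite setting we know of none for $d\le k-2$, even for a single hypergraph. In this paper we solve both problems for all $k$ and $d$.

\begin{theorem}\label{main}
Let $k>d\ge1$ be integers and $\eps>0$. There is $n_0$ such that the following holds for $n\ge n_0$. If $F_1,\ldots,F_{kn}$ are $k$-partite $k$-graphs on the same classes of size $n$, and
\[
\delta_d(F_c)\ge(1-\beta_{k-d}+\eps)n^{k-d}\quad\text{for all } c\in[kn],
\]
then $\{F_1,\ldots,F_{kn}\}$ admits a rainbow tight Hamilton cycle.
\end{theorem}

\begin{theorem}\label{main2}
Let $k>d\ge1$ be integers and $\eps>0$. There is $n_0$ such that the following holds for $n\ge n_0$. If $F_1,\ldots,F_n$ are $k$-graphs on the same $n$ vertices, and
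\[
\delta_d(F_c)\ge(1-\beta_{k-d}+\eps){n-d\choose k-d}\quad\text{for all } c\in[n],
\]
then $\{F_1,\ldots,F_n\}$ admits a rainbow tight Hamilton cycle.
\end{theorem}

Thus the degree condition of Theorem \ref{LW}, raised by $\eps n^2$ and imposed on $3n$ colours, already forces a rainbow tight Hamilton cycle. Taking all $F_c$ equal in Theorem \ref{main2} gives the conjecture above. That special case may overlap with \cite{LWZZ}, and we claim no priority for it; our subject is the rainbow and partite statements. Both theorems are asymptotic, and we do not determine the exact thresholds.

The construction of Han and Zhao shows that the constant is best possible in both theorems. Let $\ell=k-d$ and $p=\lceil\ell/2\rceil/(\ell+1)$. Let $X$ contain a proportion $p+o(1)$ of each class (of the vertex set, in the non-partite case), and let $i$ be an integer nearest to $kp$. Let every $F_c$ consist of all possible edges $e$ with $|e\cap X|\ne i$. The largest point probability of ${\rm Bin}(\ell,p)$ is $\beta_\ell$, so every relative $d$-degree is at least $1-\beta_\ell-o(1)$. Along a tight cycle, $|e\cap X|$ changes by at most one in each step, so it is always at least $i+1$ or always at most $i-1$. On a Hamilton cycle its average would be $kp+o(1)$, which is impossible.

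For graphs, Bowtell, Morris, Pehova and Staden \cite{BMPS} proved that minimum degree $(1/2+\eps)n$ even allows one to prescribe the colour at every position of the cycle. This fails for hypergraphs, so the freedom to order the colours is essential in Theorem \ref{main2}.

\begin{proposition}\label{pattern}
For even $n$ there are $3$-graphs $F_0,F_1$ on the same $n$ vertices, both with minimum vertex degree at least $(5/8-o(1)){n\choose2}$, such that no tight Hamilton cycle has its edges alternately in $F_0$ and $F_1$.
\end{proposition}

We now fix notation that lets us prove the two theorems together. We write $x\ll y$ if $x$ is chosen small enough in terms of $y$. Throughout, $\ell=k-d$, $\beta=\beta_\ell$, and $\eps$ is small. Let $N$ be the total number of vertices, which is also the number of colours. Vertices and colours are both called \emph{elements}. As in \cite{LW}, we regard the colours as an additional class $V_0=[N]$. In the partite case $V_1,\ldots,V_k$ are the classes; in the non-partite case they all equal the vertex set. Define
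\[
\Omega=V_0\times V_1\times\cdots\times V_k,\qquad H=\{(c,v_1,\ldots,v_k)\in\Omega\ |\ \{v_1,\ldots,v_k\}\in E(F_c)\}.
\]
For a $d$-set $I\subseteq[k]$, an \emph{$I$-root} is a tuple $\sigma\in V_0\times\prod_{i\in I}V_i$. For $X\subseteq\Omega$, let $X_\sigma\subseteq\prod_{i\in[k]\setminus I}V_i$ be the set of tuples that extend $\sigma$ to a point of $X$. Outside Section 2, $\P$ denotes the uniform measure on the product in question. After halving $\eps$, both hypotheses take the following form.

\begin{observation}\label{obs}
For large $N$, every root $\sigma$ with distinct vertices satisfies $\P(H_\sigma)\ge1-\beta+\eps$.
\end{observation}

A \emph{rainbow path} is a sequence of at least $k$ distinct vertices whose windows have distinct colours, each window being an edge of the $k$-graph of its colour. For $X\subseteq H$, it is an \emph{$X$-path} if its first and last windows, read in order and preceded by their colours, are points of $X$. Paths are \emph{disjoint} if they share no element.

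The paper is organized as follows. Section 2 contains two sharp inequalities in product spaces, from which the constant $\beta$ arises. They provide connectivity and fractional matchings, the two properties singled out in \cite{LS22}. In Section 3 we find a large part of $H$ in which any two points have many short rainbow connections. Section 4 gives an absorbing lemma for vertices and colours, and Section 5 gives an almost spanning collection of rainbow paths. Theorems \ref{main} and \ref{main2} are proved in Section 6, and Proposition \ref{pattern} in Section 7.

\section{Thin cuts in product spaces}

In this section, a \emph{space} is a product of at most $\ell$ finite probability spaces, with the product measure $\P$. Points of measure zero are allowed, and the number of factors is the \emph{dimension}. In any product set, a \emph{line in direction $i$} is obtained by fixing all coordinates except the $i$th. Two distinct points on a common line are \emph{adjacent}, and components of a set refer to this relation. Let $\Gamma(S)$ consist of $S$ and all points adjacent to a point of $S$.

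A \emph{cut} is a partition $(A,B,C)$ of a space in which no point of $A$ is adjacent to a point of $C$. It is \emph{thin} if $\P(B)<\beta$, and \emph{dominant} if it is thin and $\P(A)\ge\P(C)$. We will show that the first parts of two dominant cuts always meet. First we need a fact about binomial distributions.

\begin{lemma}\label{binom}
Let $m\le\ell$ and $Y\sim{\rm Bin}(m,p)$. Let $0\le v<u\le m+1$ be integers with $\P(v\le Y<u)<\beta$. If $\P(Y\ge u)\ge\P(Y<v)$, then $p>u/(m+1)$. If $\P(Y\ge u)\le\P(Y<v)$, then $p<v/(m+1)$.
\end{lemma}

\pf The second statement is the first one applied to $m-Y$. For the first we use two claims.

\medskip
\textbf{Claim 1.} If $0\le j\le m$ and $j\le(m+1)p\le j+1$, then $\P(Y=j)\ge\beta$.
\medskip

Let $g_i=i^i/i!$ with $g_0=1$, and let $G(a,b)=g_ag_b/g_{a+b}$. As a function of $p$, the probability $\P(Y=j)$ is unimodal. Its values at the ends of the interval are $G(j,m+1-j)$ and $G(j+1,m-j)$. The ratio $g_{i+1}/g_i$ equals $1$ for $i=0$ and $(1+1/i)^i$ for $i\ge1$, so it increases with $i$. Hence $G$ is nonincreasing in each argument, and for fixed $a+b$ it is smallest when $|a-b|\le1$. Both values are therefore at least $G(\lceil\ell/2\rceil,\lfloor\ell/2\rfloor+1)=\beta$.

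\medskip
\textbf{Claim 2.} If $1\le j\le m$ and $p\le j/(m+1)$, then $\P(Y>j)<\P(Y<j)$.
\medskip

By monotonicity, assume that $p=j/(m+1)$. Put $h=m+1-j$ and $D_r=\P(Y=j+r)-\P(Y=j-r)$. For $0\le r\le\min\{j,h-1\}$ let $\rho_r=\P(Y=j+r)/\P(Y=j-r)$. Then $\rho_0=1$ and
\[
\frac{\rho_r}{\rho_{r-1}}=\frac{1-1/h-r(r-1)/h^2}{1+1/j-r(r-1)/j^2},
\]
which is less than $1$ exactly when $r(r-1)(1/j-1/h)<1$. If $j\ge h$, it follows that all $D_r\le0$. If $j<h$, then $\rho_r$ first decreases and afterwards does not decrease, and $D_r\ge0$ for $r>j$. In both cases there is $r_0\ge1$ such that $(r-r_0)D_r\ge0$ for all $r\ge1$. Thus $r_0\sum_{r\ge1}D_r\le\sum_{r\ge1}rD_r=mp-j<0$, which proves Claim 2.

\medskip
By Claim 1, $(m+1)p\notin[v,u]$. If $(m+1)p<v$, then Claim 2 gives $\P(Y\ge u)\le\P(Y>v)<\P(Y<v)$, contrary to the assumption. \qed

Harper \cite{Har} showed that binomial threshold sets solve the vertex-isoperimetric problem in products of large complete graphs. We need a version for two cuts at once, which we prove directly. A \emph{frame} is a quadruple $S=(S_1,S_2,S_3,S_4)$ of subsets of a space such that
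\[
\Gamma(S_1)\subseteq S_2,\qquad\Gamma(S_3)\subseteq S_4,\qquad S_1\subseteq S_4.
\]
Its \emph{profile} is $\pi(S)=(\P(S_1),\ldots,\P(S_4))$. A frame on $\{0,1\}^m$ is \emph{monotone} if its four sets are increasing. It is \emph{binomial} if all coordinates have the same \emph{bias} $\P(x_i=1)=p$ and $S_r=\{x\ |\ \sum_ix_i\ge u_r\}$ for some integers $0\le u_r\le m+1$.

Unions, intersections and inclusions of frames are taken entry by entry. Frames $S,T$ on the same space are \emph{compatible} if $S_1\subseteq T_2$, $T_1\subseteq S_2$, $S_3\subseteq T_4$ and $T_3\subseteq S_4$. Fixing one coordinate splits a frame into pairwise compatible frames, its \emph{slices}. Conversely, pairwise compatible frames, with any probability weights, are the slices of a frame with one more coordinate, whose profile is the weighted average of theirs. Unions and intersections of members of a pairwise compatible family are frames, and adding them keeps the family pairwise compatible.

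\begin{lemma}\label{reduction}
Let $\Phi,\Psi$ be linear functions on $\mathbb R^4$, let $\phi,\psi\in\mathbb R$, and let $W\subseteq\mathbb R^4$ be open. Let $\Pi$ be the set of profiles $\pi$ of frames with $\Psi(\pi)=\psi$ and $\Phi(\pi)\le\phi$. If $\Pi$ meets $W$ but not the boundary of $W$, then $\Pi\cap W$ contains the profile of a binomial frame.
\end{lemma}

\pf Call a frame \emph{admissible} if its profile is in $\Pi\cap W$. A path in $\Pi$ that starts in $W$ stays in $W$. So admissibility is preserved whenever we move weights continuously with $\Psi$ fixed and $\Phi$ not increasing.

\medskip
\textbf{Claim 1.} Every admissible frame can be replaced by an admissible monotone frame without increasing $\Phi$ or the dimension.
\medskip

We treat the coordinates in turn. Let $S^a$ be the slices in the current coordinate, and let $\mu$ be its measure. For $\tau\in(0,1]$ put $T^\tau=\bigcup_{J:\,\mu(J)\ge\tau}\bigcap_{a\in J}S^a$. A point $z$ lies in $T^\tau_r$ exactly when $\mu(\{a\ |\ z\in S^a_r\})\ge\tau$. Hence the frames $T^\tau$ form a finite, pairwise compatible chain, and their average profile is $\pi(S)$. Use them as the new slices. The weightings with $\Psi=\psi$ form a polytope whose vertices have at most two nonzero weights. Move along a segment to a vertex at which $\Phi$ is no larger, and discard the slices of weight zero. If two slices remain, label the larger one $1$ and the other $0$; if one remains, drop the coordinate. Unions and intersections preserve monotonicity in the coordinates already treated. This proves Claim 1.

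\medskip
There are finitely many monotone quadruples of sets, and the biases range over a compact set. So Claim 1 and the assumption on $W$ imply that $\Phi$ attains its minimum over admissible frames. Call the minimizers \emph{optimal}, and let $m$ be their least dimension. An optimal frame on $\{0,1\}^m$ has no bias equal to $0$ or $1$. Among the optimal monotone frames on $\{0,1\}^m$, choose $S$ with $\sum_r|S_r|$ largest. If $m\le1$ we are done. Otherwise take any two coordinates, say $1$ and $2$, with biases $s$ and $t$. Let $S^{ab}$ be obtained by fixing $x_1=a$ and $x_2=b$.

\medskip
\textbf{Claim 2.} $S^{01}=S^{10}$.
\medskip

Put $S^\cup=S^{01}\cup S^{10}$ and $S^\cap=S^{01}\cap S^{10}$. The frames $S^{01}$ and $S^{10}$ are compatible, because $S_1^{01}\subseteq S_2^{00}\subseteq S_2^{10}$, and likewise for the other three inclusions. Thus $S^{01},S^{10},S^\cup,S^\cap$ are compatible with one another, with $S^{00}$, and with $S^{11}$. Write $[P,Q]$ for the frame with slices $P$ at $x_2=1$ and $Q$ at $x_2=0$. The four frames
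\[
R_1=[S^{11},S^{10}],\quad R_0=[S^{01},S^{00}],\quad R_1'=[S^{11},S^\cap],\quad R_0'=[S^\cup,S^{00}]
\]
are then pairwise compatible, and $S$ has slices $R_1,R_0$ with weights $s,1-s$. For a small $\zeta>0$, move weight $\zeta t$ from $R_1$ to $R_1'$ and weight $\zeta(1-t)$ from $R_0$ to $R_0'$. The profile changes by
\[
\zeta t(1-t)\big(\pi(S^\cap)-\pi(S^{10})+\pi(S^\cup)-\pi(S^{01})\big)=0.
\]
So we have an optimal frame in which all four slices have positive weight. Their images under $(\Psi,\Phi)$ are collinear. Indeed, otherwise the image of $S$ is interior to their convex hull, and we can decrease $\Phi$ with $\Psi$ fixed. The image of $S$ lies between those of $R_1$ and $R_0$. Hence it lies between the image of $R_0'$ and that of $R_0$ or $R_1$, and some weighting of this pair is optimal.

If the pair is $R_0',R_0$, then the frames obtained by fixing $x_1$ and $x_2$ are among $S^\cup,S^{01},S^{00}$, and so are pairwise compatible. We may then regard $(x_1,x_2)$ as one coordinate, contradicting the choice of $m$. So the pair is $R_0',R_1$. Since $R_0'\subseteq R_1$, it gives an optimal monotone frame, namely $S$ with $S^{01}$ replaced by $S^\cup$ and a new bias. The maximality of $\sum_r|S_r|$ yields $S^{10}\subseteq S^{01}$. Exchanging the two coordinates proves Claim 2.

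\medskip
\textbf{Claim 3.} $s=t$.
\medskip

We follow an argument of Hoeffding \cite{Hoe}. By Claim 2, the profile is an affine function of $(s+t,st)$. As $(s,t)$ ranges over $[0,1]^2$, this pair ranges over a region lying below the parabola $y=x^2/4$. The boundary of the region consists of an arc of the parabola, where $s=t$, and two segments, where one bias is $0$ or $1$. If $s\ne t$, our point is interior. Take a line through it on which $\Psi$ is constant. By optimality $\Phi$ is constant on this line too. Follow the line in both directions until it reaches the boundary. A chord of the parabola lies above the parabola, so one of the two endpoints has a bias equal to $0$ or $1$. This contradicts the choice of $m$ and proves Claim 3.

\medskip
Claims 2 and 3 hold for every pair of coordinates, so $S$ is binomial. \qed

\begin{theorem}\label{meet}
No thin cut $(A,B,C)$ has $\P(A)=\P(C)$. If $(A,B,C)$ and $(A',B',C')$ are dominant cuts of the same space, then $A\cap A'\ne\emptyset$.
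\end{theorem}

\pf Suppose that a thin cut has $\P(A)=\P(C)$. Apply Lemma \ref{reduction} with $\Psi=\pi_1+\pi_2$, $\Phi=\pi_2-\pi_1$ and $W=\mathbb R^4$, taking $\psi$ and $\phi$ to be their values at the frame $(A,A\cup B,A,A\cup B)$. We obtain a binomial frame with $\pi_1+\pi_2=1$ and $\pi_2-\pi_1<\beta$. Since $0<\pi_1<1$, we have $1\le u_1\le m$, and so $u_2<u_1$. Lemma \ref{binom} now gives $u_1<(m+1)p<u_2$, a contradiction.

Next suppose that $A\cap A'=\emptyset$. Then $(A,A\cup B,C',C'\cup B')$ is a frame. Let
\[
\Psi=(\pi_2-\pi_1)-(\pi_4-\pi_3),\quad\Phi=(\pi_2-\pi_1)+(\pi_4-\pi_3),\quad W=\{\pi_1+\pi_2>1>\pi_3+\pi_4\},
\]
and let $\psi,\phi$ be the values at this frame. Every profile in $\Pi$ has $\pi_2-\pi_1\le\P(B)<\beta$ and $\pi_4-\pi_3\le\P(B')<\beta$. By the first part, $\Pi$ avoids the boundary of $W$, and our frame has its profile in $W$. Lemma \ref{reduction} gives a binomial frame with profile in $\Pi\cap W$. For it, $\pi_1>0$ and $\pi_4<1$. Hence $1\le u_4\le u_1\le m$, $u_2<u_1$ and $u_4<u_3$. Applying Lemma \ref{binom} to $(v,u)=(u_2,u_1)$ and to $(v,u)=(u_4,u_3)$, we get $u_1<(m+1)p<u_4$, a contradiction. \qed

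\begin{corollary}\label{cor}
Write $\overline X$ for the complement of a set $X$ in a space.
\begin{itemize}
\item[$(i)$] If $\P(\overline X)<\beta$, then $X$ has a component $D$ such that $(D,\overline X,X\setminus D)$ is dominant.
\item[$(ii)$] If $(A,B,C)$ is dominant, $Z\subseteq A$ and $\P(B)+\P(Z)<\beta$, then $\P(A\setminus Z)>\P(C)$.
\item[$(iii)$] If $(A,B,C)$ is dominant and $\P(\overline X)\le\beta-\eps$, then $\P(A\cap X)\ge\eps$.
\end{itemize}
\end{corollary}

\pf $(i)$ The quantity $\P(\overline X)$ is linear in the measure of each coordinate. So we can deform these measures to point masses, one after another and continuously, without increasing $\P(\overline X)$. We end at a point of $X$; let $D$ be its component. During the deformation $\P(D)-\P(X\setminus D)$ is continuous and, by Theorem \ref{meet}, never zero. It equals $1$ at the end, so it was positive at the start.

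$(ii)$ Otherwise $(C,B\cup Z,A\setminus Z)$ is dominant, while $A\cap C=\emptyset$.

$(iii)$ Otherwise $(i)$ applies to $X\setminus A$ and gives a dominant cut whose first part avoids $A$. \qed

The next theorem will supply fractional matchings. Its first step is a weighted double count in the spirit of Frankl's shadow inequality \cite{Fr}.

\begin{theorem}\label{weights}
Let $(A,B,C)$ be a dominant cut and $t\ge0$. For each $i$, let $y_i$ be a function of the $i$th coordinate with $\E y_i=0$ and $y_i\ge-t$. Then $\sum_iy_i\le t$ at some point of $A$.
\end{theorem}

\pf If $t=0$, then every $y_i$ vanishes almost surely, and we are done as $\P(A)>0$. Let $t>0$, and suppose that $\sum_iy_i>t$ on $A$. Write $y_i^+$ and $y_i^-$ for the positive and negative parts of $y_i$. Let $h$ be the number of $i$ with $y_i>0$, let $L=\sum_iy_i^-$, and let $L_i=L-y_i^-$. Put $a_s=\P(A\cap\{h=s\})$ and $b_s=\P(B\cap\{h=s\})$. Note that $a_0=0$.

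Fix $s\ge1$. Let $E_i$ be the event that the line in direction $i$ through our point meets $A$ and that $y_j>0$ for exactly $s-1$ indices $j\ne i$. Neither $E_i$ nor $L_i$ depends on the $i$th coordinate. On $A$ we have $\sum_iy_i^+>t+L$. Since $\E y_i^+=\E y_i^-$,
\[
a_s\le\sum_i\E\Big[\frac{{\bf 1}_{E_i}\,y_i^+}{t+L_i}\Big]=\sum_i\E\Big[\frac{{\bf 1}_{E_i}\,y_i^-}{t+L_i}\Big]\le a_{s-1}+b_{s-1}.
\]
For the last step, observe that a point of $E_i$ with $y_i<0$ lies in $A\cup B$ and satisfies $h=s-1$ and $t+L_i\ge L>0$. By induction, $a_s\le\sum_{r<s}b_r$.

For $-1\le s\le\ell$ define
\[
A_s=A\cap\{h>s\},\qquad B_s=(B\cap\{h\ge s\})\cup(A\cap\{h=s\}),
\]
and let $C_s$ be the rest of the space. This is a cut, since $h$ changes by at most one between adjacent points. It is thin, since $\P(B_s)=a_s+\sum_{r\ge s}b_r\le\P(B)$. It is dominant for $s=-1$, and it is not dominant for $s=\ell$ because $A_\ell=\emptyset$. So for some $s$, both $(A_{s-1},B_{s-1},C_{s-1})$ and $(C_s,B_s,A_s)$ are dominant. But $A_{s-1}\subseteq A_s\cup B_s$, contradicting Theorem \ref{meet}. \qed

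\section{Connecting lemma}

In this section we return to $H$ and find a large subset of it that is well connected.

Let $x,y\in H$. Write down the vertices of $x$, then some further vertices whose number is divisible by $k$, and then the vertices of $y$. Give a colour to every window other than the first and the last, so that each of these windows is an edge of the $k$-graph of its colour. The list of added vertices and colours is a \emph{connection} from $x$ to $y$, and its length is its \emph{size}. A connection is \emph{proper} if its elements are distinct and do not occur in $x$ or $y$.

Connections will come from walks in $H$. A \emph{step in direction $i$} moves a point along its line in direction $i$. A \emph{sweep} consists of $2k$ steps, in the directions $1,0,2,0,\ldots,k,0$. Given a sequence of sweeps inside $H$, list the new vertices after those of the initial point, and give each new window the colour chosen just after its last vertex. Then every window is an edge of the $k$-graph of its colour.

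\begin{lemma}\label{core}
Let $0<\delta\ll\eps,1/k$. There are $\lambda,\xi>0$ and $q\in\mathbb N$ such that, for large $N$, some $K\subseteq H$ has the following properties.
\begin{itemize}
\item[{\rm(K1)}] $\P(K)\ge\P(H)/2+\eps/10$. In particular, $\P(K)\ge1/4$.
\item[{\rm(K2)}] For each $d$-set $I\subseteq[k]$, all but a proportion $\delta$ of the $I$-roots $\sigma$ are \emph{good}: there is a cut $(K_\sigma,B,C)$ with $\P(B)\le\beta-\eps/2$ and $\P(K_\sigma)\ge\P(C)+\eps/4$.
\item[{\rm(K3)}] Every line that meets $K$ has at least a proportion $\lambda$ of its points in $K$.
\item[{\rm(K4)}] For all $x,y\in K$ there are at least $\xi N^q$ proper connections of size $q$ from $x$ to $y$.
\end{itemize}
\end{lemma}

We call such a set $K$ a \emph{$\delta$-core}. Note that an element lies in at most $qN^{q-1}$ of the connections in (K4).

\medskip
\pf Choose $\lambda\ll\delta$. We maintain sets $K\subseteq H'\subseteq H$ such that no point of $K$ is adjacent to a point of $H'\setminus K$. Start with $K=H'=H$, and apply the following operations as long as possible.
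\begin{itemize}
\item[(a)] If some line has a positive proportion less than $\lambda$ of its points in $K$, delete these points from $K$ and $H'$.
\item[(b)] Suppose that $A\subseteq K$ satisfies $|A|\le|K|/2$ and
\begin{equation}\label{sparse}
\sum_{\text{lines }\Lambda}\min\{|\Lambda\cap A|,\,|\Lambda\cap(K\setminus A)|\}<\lambda|A|.
\end{equation}
On every line, delete the smaller of the two sets from $K$ and $H'$, breaking ties arbitrarily. Then remove the remaining points of $A$ from $K$, but keep them in $H'$.
\end{itemize}
Each operation shrinks $K$, so the process stops, and then (K3) holds. No line is used twice in (a), and the sets $A$ in (b) are disjoint. Therefore $\P(H\setminus H')\le(k+2)\lambda$. Every component of $H'$ outside $K$ lies in one of the sets $A$, so its measure is at most $\P(H)/2$.

\medskip
\textbf{Claim 1.} (K1) and (K2) hold.
\medskip

Fix $I$, and call an $I$-root $\sigma$ \emph{regular} if $\P(H'_\sigma)\ge1-\beta+\eps/2$. By Observation \ref{obs} and Markov's inequality, all but a proportion $\delta/(d+2)$ of the roots are regular. For regular $\sigma$, let $D_\sigma$ be the component of $H'_\sigma$ given by Corollary \ref{cor}$(i)$. Applying Corollary \ref{cor}$(ii)$ to a set $Z\subseteq D_\sigma$ with $\eps/4\le\P(Z)<\eps/2$, we obtain
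\begin{equation}\label{margin}
\P(D_\sigma)\ge\P(H'_\sigma\setminus D_\sigma)+\eps/4.
\end{equation}
If two regular roots $\sigma,\sigma'$ differ in one entry, then $D_\sigma$ meets $D_{\sigma'}$ by Theorem \ref{meet}. So $\{\sigma\}\times D_\sigma$ and $\{\sigma'\}\times D_{\sigma'}$ lie in the same component of $H'$.

Take two independent uniform roots, and change the first into the second one entry at a time. Each of the $d+2$ roots in this sequence is uniform, so all are regular with probability at least $1-\delta$. Hence one component $Q$ of $H'$ contains $\{\sigma\}\times D_\sigma$ for at least a proportion $1-\delta$ of the roots. By (\ref{margin}),
\[
\P(Q)\ge\P(H')/2+\eps/8-\delta\ge\P(H)/2+\eps/10.
\]
Thus $Q\subseteq K$, which gives (K1). For these roots $D_\sigma\subseteq K_\sigma$, so the cut $(K_\sigma,\overline{H'_\sigma},H'_\sigma\setminus K_\sigma)$ gives (K2).

\medskip
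\textbf{Claim 2.} (K4) holds.
\medskip

Give $K$ the uniform probability measure. Let $P_i$ be the transition matrix that moves a point to a uniform point of $K$ on its line in direction $i$. It is an orthogonal projection on $L^2(K)$. Since (\ref{sparse}) fails for all $A$ with $|A|\le|K|/2$, and $ab/(a+b)\ge\min\{a,b\}/2$, the reversible chain $\frac1{k+1}\sum_iP_i$ has conductance at least $\lambda/(2k+2)$. A reversible chain with conductance $\varphi$ has spectral gap at least $\varphi^2/2$ \cite{SJ}. So for every $f$ of mean zero there is $i$ with
\[
\|f-P_if\|^2\ge\frac{\lambda^2}{8(k+1)^2}\|f\|^2.
\]
Let $f=f_0,f_1,\ldots,f_{2k}=Tf$ be the successive images of $f$ under the projections of a sweep. Some $f_j$ lies in the range of this $P_i$. By Pythagoras' theorem and the Cauchy--Schwarz inequality,
\[
\|f\|^2-\|Tf\|^2=\sum_{r=1}^{2k}\|f_r-f_{r-1}\|^2\ge\frac{\|f-f_j\|^2}{2k}\ge\frac{\|f-P_if\|^2}{2k}\ge\frac{\lambda^2}{16k(k+1)^2}\|f\|^2.
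\]

Let $g$ be the density, relative to the uniform measure on $K$, of the position after one random sweep from $x$. Let $g'$ be the corresponding density for one sweep from $y$ with the steps in reverse order. By (K3), a step in direction $i$ takes any given value with probability at most $1/(\lambda|V_i|)$. Summing over the $k-1$ intermediate colours gives $g,g'\le\lambda^{-2k}$. The probability of being at $y$ after $M$ sweeps from $x$ is
\[
\frac{\langle T^{M-2}g,g'\rangle}{|K|}=\frac{1+\langle T^{M-2}(g-1),g'-1\rangle}{|K|}\ge\frac1{2N^{k+1}},
\]
provided $M$ is large in terms of $\lambda$ and $k$. Each trajectory has probability at most $(\lambda N/k)^{-2kM}$. So there are at least $\frac12(\lambda/k)^{2kM}N^q$ trajectories from $x$ to $y$, where $q=2kM-k-1$. They give distinct connections of size $q$, and only $O(N^{q-1})$ of these are not proper. Thus we may take $\xi=\frac14(\lambda/k)^{2kM}$. \qed

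\section{Absorbing lemma}

In this section we construct a path that can take in a small set of unused vertices and colours. The method is due to R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, and our absorbers are coloured versions of those in \cite{RRRSS,PRRS}.

Put $i(j)=j$ for $1\le j\le k$ and $i(j)=0$ for $k<j\le2k$. A \emph{packet} is a tuple $(v_1,\ldots,v_{2k})$ of distinct elements with $v_j\in V_{i(j)}$. So it consists of $k$ vertices and $k$ colours.

A \emph{box} is a product $W_0\times\cdots\times W_k$ of disjoint ordered sets $W_i\subseteq V_i$ of size $s=2k+1$. We use the standard fact \cite{Er}, proved by $k+1$ applications of Jensen's inequality, that a set $X\subseteq\Omega$ with $\P(X)\ge\alpha$ contains at least a proportion $\alpha^{s^{k+1}}-O(1/N)$ of all boxes.

\begin{lemma}\label{absorb}
Let $K$ be a $\delta$-core with constants $\lambda,\xi,q$, and let $0<1/N\ll\eta\ll\rho\ll\lambda,\xi,1/q,\delta$. Let $K'\subseteq H$ satisfy {\rm(K1)}, and let $R$ be a set of at most $\eta N$ elements. Then there is a $K'$-path $P$ such that
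\begin{itemize}
\item[$(i)$] $P$ avoids $R$, has at most $\rho N$ elements, and its number of vertices is congruent to $N$ modulo $k$;
\item[$(ii)$] for any at most $\eta N$ disjoint packets that avoid $P$, there is a rainbow path whose elements are those of $P$ and of the packets, and whose first and last windows and their colours are those of $P$.
\end{itemize}
\end{lemma}

\pf For $x\in\Omega$ and $v\in V_i$, let $x^{i\to v}$ be $x$ with its $i$th entry replaced by $v$. Say that $v$ \emph{fits} a box $Q$ in direction $i$ if $x^{i\to v}\in H$ for all $x\in Q$.

Consider boxes $Q_0,Q_1,\ldots,Q_{2k}\subseteq K$ with no elements in common. Let $u_1,\ldots,u_k$ be the first vertices of the parts $W_1,\ldots,W_k$ of $Q_0$, and let $u_{k+1},\ldots,u_{2k}$ be its first $k$ colours. The sequence of boxes is an \emph{absorber} for the packet $(v_1,\ldots,v_{2k})$ if, for each $j\in[2k]$, both $u_j$ and $v_j$ fit $Q_j$ in direction $i(j)$.

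An absorber determines $2k+1$ disjoint $K$-paths, independently of the packet. The path $P_0$ has $2k$ vertices and $k+1$ colours from $Q_0$, none of them among the $u_j$. For $j\in[2k]$, take a path with $3k$ vertices and $2k+1$ colours from $Q_j$. If $j\le k$, replace its $(k+j)$th vertex by $u_j$; if $j>k$, replace the colour of its middle window by $u_j$. Call the result $P_j$. To absorb the packet, replace $u_j$ by $v_j$ in each $P_j$, insert $u_1,\ldots,u_k$ in the middle of $P_0$, and colour the $2k-1$ inner windows of the new path with the old inner colours and $u_{k+1},\ldots,u_{2k}$. No first or last window changes, nor does its colour.

\medskip
\textbf{Claim.} Let $a=(k+1)s^2$ be the number of elements in an absorber. Every packet has at least $\alpha N^a$ absorbers, where $\alpha>0$ depends only on $\lambda,\eps,k$.
\medskip

Let $0\le i\le k$ and $u,v\in V_i$. Call $u$ a \emph{partner} of $v$ in direction $i$ if, with probability at least $\eps/3$, a uniform $x\in\Omega$ has $x^{i\to u}\in K$ and $x^{i\to v}\in H$. Fix $v$, and choose a $d$-set $I\subseteq[k]$ with $i\in I\cup\{0\}$. By (K2), for all but a proportion $2\delta$ of the $u\in V_i$, at least half of the $I$-roots $\sigma$ with $\sigma_i=u$ are good. Let $\sigma'$ be $\sigma$ with its $i$th entry replaced by $v$. Apart from a proportion $O(1/N)$ of the roots, $\sigma'$ has distinct vertices. If also $\sigma$ is good, then $\P(K_\sigma\cap H_{\sigma'})\ge\eps$ by Observation \ref{obs} and Corollary \ref{cor}$(iii)$. So all these $u$ are partners of $v$.

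Now fix a packet. The points $x\in K$ such that $x_{i(j)}$ is a partner of $v_j$ for every $j$ have measure at least $1/4-4k\delta\ge1/8$. Choose $Q_0$ inside this set. Then $u_j$ is a partner of $v_j$, and by (K3),
\[
\P\big(\{x\in K\ |\ x^{i(j)\to u_j}\in H\text{ and }x^{i(j)\to v_j}\in H\}\big)\ge\lambda\eps/3.
\]
Choose $Q_j$ inside this set. Each choice can be made in a constant proportion of all possible ways, and only $O(N^{a-1})$ of the resulting sequences repeat an element. This proves the Claim.

\medskip
Let $\eta\ll\rho'\ll\rho$. Select each sequence that is an absorber for some packet independently with probability $\rho'N^{1-a}$. By Chernoff's and Markov's inequalities, with positive probability at most $2\rho'N$ sequences are selected, at most $2a^2\rho'^2N$ pairs of them share an element, and every packet has at least $\alpha\rho'N/2$ selected absorbers. Delete all members of these pairs, and then the at most $\eta N$ absorbers that meet $R$. The remaining absorbers are disjoint, and every packet still has at least $\eta N$ of them.

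Next we correct the residue. Let $r\in\{0,\ldots,k-1\}$ be congruent to $N$ modulo $k$, and suppose that $r>0$, so that we are in the non-partite case. The map $\omega(c,v_1,\ldots,v_k)=(c,v_2,\ldots,v_k,v_1)$ preserves $H$, so (K1) gives $\P(K\cap\omega^{-1}(K))\ge\eps/5$. In a box inside $K\cap\omega^{-1}(K)$, a path with $2k+1$ vertices that visits $W_1,\ldots,W_k$ cyclically is a $K$-path. Choose $r$ such paths, disjoint from each other, from $R$ and from the absorbers.

Similarly $\P(K\cap K')\ge\eps/5$. Choose two points $x,y\in K\cap K'$, disjoint from each other and from all elements mentioned so far, and regard them as paths with one window. Using (K4), join $x$, the paths of all absorbers, the $r$ extra paths and $y$ into a single path $P$, greedily and avoiding $R$. This is possible because fewer than $\xi N/q$ elements have to be avoided at any time. Property $(i)$ holds since $\rho'\ll\rho$ and connections add a multiple of $k$ vertices. For $(ii)$, assign a different absorber to each packet. \qed

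\section{Almost spanning collections of rainbow paths}

In this section we cover almost all elements outside a given small set by long $K$-paths. We first find a well spread fractional matching in $K$. Then we turn it into a distribution on paths by a random walk, an idea also used in \cite{JKS}.

Let $K$ be a $\delta$-core and let $Z$ be a set of at most $\rho N$ elements. Put $V_i'=V_i\setminus Z$ and $\Omega'=\prod_{i=0}^kV_i'$. We write $\P'$ for the uniform measure on a product of sets $V_i'$. The $i$th marginal of a distribution $\nu$ on $\Omega'$ is denoted by $\nu_i$.

\begin{lemma}\label{frac}
Let $\rho\ll\eps,1/k$ and $\delta\ll\gamma\ll\eps,1/k$. There are $C=C(\gamma,\eps,k)$ and a probability distribution $\nu$ on $K\cap\Omega'$ such that $\nu(x)\le2C/|\Omega'|$ for all $x$, and $\nu_i(v)\le(1+2\gamma)/|V_i'|$ for all $i$ and all $v\in V_i'$.
\end{lemma}

\pf Let $\tau=\gamma/(2k+2)$ and $C=6/(\eps\tau^k)$. All expectations below are taken under $\P'$.

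\medskip
\textbf{Claim.} For any functions $w_i:V_i'\to[-1,1]$, $0\le i\le k$, the set $G$ of points $x\in K\cap\Omega'$ with $\sum_i(w_i(x_i)-\E w_i)\le\gamma$ satisfies $\P'(G)\ge1/C$.
\medskip

Choose $m_i\in[-1,1]$ with $\P'(w_i<m_i)\le\tau\le\P'(w_i\le m_i)$. Put $w_i^*=\max\{w_i,m_i\}$, $y_i=w_i^*-\E w_i^*$ and $t_i=\E w_i^*-m_i\ge0$. Then $w_i-\E w_i\le y_i+2\tau$. Also $y_i\ge-t_i$, with equality on a set $U_i$ of measure at least $\tau$. Let $t=\max_{i\in[k]}t_i$, and let $I\subseteq[k]$ be a $d$-set containing an index at which this maximum is attained. By (K2), the good roots in $\prod_{i\in I\cup\{0\}}U_i$ have $\P'$-measure at least $\tau^{d+1}-2\delta\ge\tau^k/2$.

Fix such a root $\sigma$. Its entries satisfy $\sum_{i\in I\cup\{0\}}y_i(\sigma_i)\le-t$. Restrict its cut $(K_\sigma,B,C_\sigma)$ to the product of the sets $V_i'$ with $i\in[k]\setminus I$. Measures change by at most $k^2\rho$, so the restricted cut is dominant under $\P'$, and $\P'(B)\le\beta-\eps/3$. Let $Z_\sigma$ be the set of points in its first part with $\sum_{i\in[k]\setminus I}y_i\le t$. If $\P'(Z_\sigma)<\eps/3$, then by Corollary \ref{cor}$(ii)$ the cut stays dominant when $Z_\sigma$ is moved to the middle part. This contradicts Theorem \ref{weights}. Hence $\P'(Z_\sigma)\ge\eps/3$. As $\{\sigma\}\times Z_\sigma\subseteq G$, the Claim follows.

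\medskip
Let $\mathcal D$ be the convex set of distributions on $K\cap\Omega'$ with all point masses at most $C/|\Omega'|$. For every choice of the $w_i$, it contains the uniform distribution on $G$. By the minimax theorem, one distribution $\mu\in\mathcal D$ satisfies $\sum_i\big(\sum_v\mu_i(v)w_i(v)-\E w_i\big)\le\gamma$ for all choices of the $w_i$. In other words,
\[
\sum_{i=0}^k\sum_{v\in V_i'}\Big|\mu_i(v)-\frac1{|V_i'|}\Big|\le\gamma.
\]
On the support of $\mu$, multiply $\mu(x)$ by $\prod_i\min\{1,1/(|V_i'|\mu_i(x_i))\}$. This removes mass at most $\gamma$ and makes the $i$th marginal at most $1/|V_i'|$ everywhere. Normalizing gives $\nu$. \qed

We also need the following form of the Frankl--R\"odl--Pippenger theorem.

\begin{theorem}[Kahn \cite{Kahn}]\label{kahn}
For all $r\ge2$ and $\gamma>0$ there is $\zeta>0$ with the following property. Suppose that the edges of an $r$-graph have nonnegative weights, of total at most $1$ at each vertex and at most $\zeta$ at each pair of vertices. Then the $r$-graph has a matching whose size is at least $1-\gamma$ times the total weight.
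\end{theorem}

Let $N'=\min\{|V_0'|,k|V_1'|,\ldots,k|V_k'|\}$ in the partite case, and $N'=\min\{|V_0'|,|V_1'|\}$ in the non-partite case.

\begin{lemma}\label{cover}
Under the assumptions of Lemma \ref{frac}, let $L\ge2$ be an integer and let $N$ be sufficiently large. Then there are disjoint $K$-paths avoiding $Z$, each with $kL$ vertices, that together cover at least $(1-4\gamma)N'$ vertices.
\end{lemma}

\pf Take $\nu$ from Lemma \ref{frac}. Choose a point according to $\nu$ and perform $L-1$ sweeps. In each step, move to a point of the current line with probability proportional to $\nu$. Every point of the trajectory has distribution $\nu$, and in particular lies in $K$. The trajectory corresponds to a list of $kL$ vertices and $k(L-1)+1$ colours. Let $r$ be the length of this list.

Put $\kappa=\gamma/(4k(k+1)L)$, and call a line $\Lambda$ of $\Omega'$ \emph{light} if $\nu(\Lambda)<\kappa|\Lambda|/|\Omega'|$. The light lines have total mass at most $(k+1)\kappa$. So the trajectory meets one with probability at most $\gamma/2$. Discard all trajectories that do. In the others, a step in direction $i$ has probability at most $2C/(\kappa|V_i'|)$, so each of them has probability $O(N^{-r})$. Discard also those that repeat an element; their total probability is $O(1/N)$. The remaining trajectories are $K$-paths and have total probability at least $1-\gamma$.

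Give each of these paths a weight equal to its probability times $N'/((1+2\gamma)kL)$. A list has at most $kL$ entries with distribution $\nu_0$, and $L$ entries with distribution $\nu_i$ for each $i\in[k]$. By the bound on the marginals and the definition of $N'$, each element has total weight at most $1$. Each pair of elements has total weight $O(1/N)$. Theorem \ref{kahn}, applied to the element sets of the paths, gives at least
\[
\frac{(1-\gamma)^2N'}{(1+2\gamma)kL}\ge\frac{(1-4\gamma)N'}{kL}
\]
disjoint paths. \qed

\section{Proof of Theorems \ref{main} and \ref{main2}}

\noindent\textbf{Proof of Theorems \ref{main} and \ref{main2}.}
We use two cores, a coarse one for absorbing and a fine one for covering. Choose $\delta_1\ll\eps,1/k$, and let $\lambda_1,\xi_1,q_1$ be given by Lemma \ref{core}. Next choose
\[
\delta_2\ll\gamma\ll\eta\ll\rho\ll\lambda_1,\xi_1,1/q_1,\delta_1,
\]
and let $\xi,q$ be given by Lemma \ref{core} for $\delta_2$. Finally let $1/N\ll1/L\ll\xi,1/q,\gamma$. Let $K_1$ be a $\delta_1$-core and $K_2$ a $\delta_2$-core.

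Form a set $R$ by taking each element independently with probability $\gamma$. One element affects at most $qN^{q-1}$ connections between a given pair of points. By (K4), McDiarmid's inequality and a union bound, we can fix $R$ so that
\begin{itemize}
\item[$(i)$] $|R\cap V_i|\le2\gamma|V_i|$ for $0\le i\le k$;
\item[$(ii)$] for all $x,y\in K_2$, at least $\xi\gamma^qN^q/2$ proper connections of size $q$ from $x$ to $y$ lie in $R$.
\end{itemize}
Apply Lemma \ref{absorb} with $K=K_1$ and $K'=K_2$. It gives a $K_2$-path $P$ avoiding $R$; let $t$ be its number of vertices. Let $Z$ consist of $R$ and the elements of $P$, so that $|Z|\le2\rho N$. The path $P$ has $t-k+1$ colours, and in the partite case it has $t/k$ vertices in each class. Hence $N'\ge N-t-2\gamma N$.

Apply Lemma \ref{cover} to $K_2$ and $Z$, with $2\rho$ in place of $\rho$. Together with $P$, we obtain at most $N/L$ disjoint $K_2$-paths that avoid $R$ and cover at least $(1-6\gamma)N$ vertices. Join them cyclically by disjoint connections inside $R$. At any time at most $qN/L$ elements of $R$ have been used, and they meet at most $q^2N^q/L<\xi\gamma^qN^q/2$ connections. So by $(ii)$ this can be done greedily.

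We now have a rainbow tight cycle that contains $P$ and misses at most $6\gamma N$ vertices. Its length is congruent to $t$, and hence to $N$, modulo $k$. It misses as many colours as vertices, and in the partite case it misses equally many vertices in each class. Therefore the missing elements split into at most $6\gamma N\le\eta N$ packets. Replacing $P$ by the path from Lemma \ref{absorb}$(ii)$ yields a rainbow tight Hamilton cycle. \qed

\section{Proof of Proposition \ref{pattern}}

\noindent\textbf{Proof of Proposition \ref{pattern}.}
Let $X$ be a set of $n/2+1$ vertices. Give each pair in $X$ an independent uniform label in $\{0,1\}$. For $c\in\{0,1\}$, let $F_c$ consist of all triples except the following:
\begin{itemize}
\item[(a)] triples that meet $X$ in exactly one pair, where this pair has label $c$;
\item[(b)] triples inside $X$ in which at least two pairs have label $c$.
\end{itemize}
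A triple with at least two vertices in $X$ is missing from $F_c$ with probability $1/2$. By McDiarmid's inequality, we can fix the labels so that in both $3$-graphs each vertex of $X$ has relative degree $5/8+o(1)$ and each other vertex has relative degree $7/8+o(1)$.

Suppose that some tight Hamilton cycle has alternating colours. Since $n/2<|X|<n$, it contains a segment $u,x_1,\ldots,x_r,u'$ with $r\ge2$, all $x_i\in X$, and $u,u'\notin X$. Let $c_i$ be the colour of the window starting at $x_i$. We show that $x_ix_{i+1}$ has label $c_i$ for $1\le i<r$. For $i=1$ this follows from (a), because the window $ux_1x_2$ has colour $1-c_1$. If it holds for $i$ and $i+2\le r$, then by (b) the pair $x_{i+1}x_{i+2}$ has label $1-c_i=c_{i+1}$. In particular $x_{r-1}x_r$ has label $c_{r-1}$. By (a), the window $x_{r-1}x_ru'$ is not an edge of $F_{c_{r-1}}$, a contradiction. \qed

\end{document}
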